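# On the one-sided curvature estimate for embedded disks with quasiconformal Gauss map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colding and Minicozzi proved that an embedded minimal disk lying on one side of a plane is a graph wherever it comes close to that plane, with no assumption on its area. We prove this estimate for all embedded disks satisfying the pointwise inequality $|H|\le\delta|A|$, where $\delta>0$ is a small universal constant. No differential equation or variational structure is assumed. We also describe such disks near a point of large curvature. As consequences we obtain a limit lamination theorem and an extension of Collin's theorem on annular ends. In contrast, the properness of complete embedded disks fails for every $\delta>0$.

## 1. Introduction

Several estimates for minimal surfaces of $\mathbb R^3$ depend only on the fact that the principal curvatures have opposite signs and comparable size, that is, on the quasiconformality of the Gauss map. Simon [Si] showed this for graphs. Later, Schoen and Simon [SS] obtained a Hölder estimate for the normal of an embedded disk with quasiconformal Gauss map, with a constant depending on the area. For embedded minimal disks, Colding and Minicozzi developed a theory without area bounds. Its central result is the following.

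**Theorem 1** ([CM3]). *There is $\varepsilon>0$ with the following property. Let $\Sigma\subset B(0,2)\cap\{z>0\}$ be a compact embedded minimal disk with $\partial\Sigma\subset\partial B(0,2)$. Then every component of $\Sigma\cap B(0,1)$ that meets $B(0,\varepsilon)$ is a graph with uniformly bounded curvature.*

Meeks and Tinaglia extended Theorem 1 and the associated lamination theorem to disks of constant mean curvature [MT1, MT2]. When the mean curvature and its gradient satisfy integral bounds, Tinaglia [Ti] found multivalued graphs at the scale of the curvature, and Bourni and Tinaglia [BT] proved curvature estimates that assume a bound on the total curvature.

In this paper we ask whether Theorem 1 needs an equation at all. We write $N$ for the unit normal, $A$ for the second fundamental form and $H=\kappa_1+\kappa_2$ for the mean curvature.

**Definition 1.** A smooth surface in $\mathbb R^3$ is a *$\delta$-surface* if $|H|\le\delta|A|$ everywhere. A *$\delta$-disk* is a compact embedded $\delta$-surface diffeomorphic to a closed disk.

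For $\delta<1$ the inequality is equivalent to $|A|^2\le-2(1-\delta^2)^{-1}\kappa_1\kappa_2$, which says that the Gauss map is quasiconformal. Examples with small $\delta$ include:

- Weingarten surfaces $\kappa_1=\varphi(\kappa_2)$ with $\varphi(0)=0$ and $|\varphi'+1|\le\delta$;
- critical points of $\int F(N)$ with $F$ close to $1$ in $C^2$;
- nearly conformal harmonic immersions.

We denote points by $X=(x,z)\in\mathbb C\times\mathbb R$, balls by $B(p,r)$ and planar disks by $D(a,r)$.

**Theorem 2.** *There are universal constants $\delta_0,\varepsilon,\alpha,C>0$ with the following property. Let $\Sigma\subset\{z>0\}$ be a $\delta_0$-disk with $\partial\Sigma\cap B(0,2)=\emptyset$, and let $p\in\Sigma\cap B(0,\varepsilon)$. Then $\Sigma$ contains the graph of a function $u$ on $D(0,5/4)$ passing through $p$, and*
$$\|u\|_{C^{1,\alpha}(D(0,1))}+\|D^2u\|_{L^2(D(0,1))}\le C\,z(p).$$
*In particular, the component of $\Sigma\cap B(0,1)$ containing $p$ is a graph.*

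As in [SS], the estimate is on the Hölder norm of the normal, since no regularity of $H$ is assumed. For the same reason we measure curvature by the following radius.

**Definition 2.** For an interior point $p\in\Sigma$, let $\rho(p)$ be the largest $r\le\operatorname{dist}_\Sigma(p,\partial\Sigma)$ such that $|N-N(p)|\le1/2$ on the intrinsic ball of center $p$ and radius $r$.

**Definition 3.** Let $0<\eta\le1/100$ and $K=10/\eta^2$. We say that $\Sigma$ is *$\eta$-helicoidal at $p$ up to scale $r$*, with axis the unit vector $e$, if every $X\in\mathbb R^3$ with $K\rho(p)\le|X-p|\le r$ satisfies:

- **(H1)** $\operatorname{dist}(X,\Sigma)\le\eta|X-p|$;
- **(H2)** if $X\in\Sigma$ and $|(X-p)\times e|\ge\eta|X-p|$, then $|N(X)\times e|\le\eta$.

Thus $\Sigma$ nearly fills space around $p$, and outside a thin double cone its sheets are nearly orthogonal to the axis. The condition is empty if $r<K\rho(p)$. Theorem 2 is a consequence of the next result.

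**Theorem 3.** *For every $\eta\in(0,1/100]$ there are $\delta,c>0$ such that every $\delta$-disk $\Sigma$ is $\eta$-helicoidal at each interior point $p$ up to scale $c\operatorname{dist}(p,\partial\Sigma)$.*

The constants do not depend on the ratio $\operatorname{dist}(p,\partial\Sigma)/\rho(p)$, and a single axis serves for all intermediate scales.

The proof also extends the lamination theorem of [CM3], together with Meeks' description of its singular set [Me].

**Theorem 4.** *Let $\Sigma_i$ be $\delta_i$-disks with $\delta_i\to0$ and $\operatorname{dist}(0,\partial\Sigma_i)\to\infty$. Then a subsequence converges in $C^1$, as laminations, to one of the following:*

1. *a closed, possibly empty, family of parallel planes;*
2. *a helicoid;*
3. *away from one straight line, the foliation by planes orthogonal to that line.*

Collin [Co] solved the generalized Nitsche conjecture by proving that a properly embedded minimal annular end in a half-space has finite total curvature. We extend this as follows.

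**Theorem 5.** *Let $E$ be a properly embedded $\delta_0$-surface diffeomorphic to $\mathbb S^1\times[0,\infty)$ and contained in a half-space. Then, outside a compact set, $E$ is a graph over the exterior of a disk, and $\int_E|A|^2<\infty$. Moreover, a properly embedded simply connected $\delta_0$-surface without boundary in a half-space is a plane.*

For uniformly elliptic Weingarten surfaces, finite total curvature is the hypothesis under which the asymptotic behavior of the ends is studied in [BGLZ]. Some topological assumption is needed in the last assertion, since the half-space theorem fails for certain elliptic Weingarten equations; see [FM].

Not every part of the minimal theory survives. Complete embedded simply connected minimal surfaces are proper [CM4], but we have:

**Proposition 6.** *For every $\delta>0$, a slab of $\mathbb R^3$ contains a complete, embedded, simply connected $\delta$-surface that is not proper.*

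Let us describe the method. The proof of Theorem 1 uses stable minimal surfaces as barriers, together with the Harnack inequality for the separation between sheets. Neither tool is available for $\delta$-surfaces. Nor can one simply let $\delta\to0$: without area or curvature bounds, the limit could a priori be singular everywhere.

We blow up at an almost smallest scale where Theorem 3 fails, a device also used for the chord-arc bounds of [CM4]. The conclusion of the theorem then holds at all smaller scales. This restricts the singular set enough to classify the limit by means of the theory of minimal laminations. In particular, we do not obtain a new proof of Theorem 1.

To close the induction, we must show that the direction of the sheets does not drift over arbitrarily many scales. This is the role of Lemma 2, which replaces the estimates for embedded multivalued minimal graphs in [CM2].

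**Open problems.** Our $\delta_0$ comes from a compactness argument and is not explicit. Does Theorem 2 hold for every $\delta<1$, with constants depending on $\delta$? Does Theorem 5? Sheared helicoids show that in Theorem 3 the constant $\delta$ must tend to zero with $\eta$.

## 2. Preliminaries

From now on $\delta\le1/3$. Then at each point either $A=0$, or the principal curvatures have opposite signs and the ratio of their absolute values is at most $2$. The letter $C$ denotes universal constants, except in the proofs of Theorem 5 and Proposition 6, where it may depend on the surface.

### 2.1. Graphs

Suppose that the graph of $u$ is a $\delta$-surface and $|\nabla u|\le1$. Let $g^{jk}(\nabla u)$ be the inverse of the induced metric. Then
$$|g^{jk}(\nabla u)u_{jk}|\le\delta|D^2u|,\qquad |D^2u|^2\le-C\det D^2u.\tag{2.1}$$
So, up to a reflection, $G=\nabla u$ is quasiregular. This property is invariant under conformal changes of the independent variable. The estimates of Morrey and Nirenberg [GT, Chapter 12] give a universal $\alpha>0$ such that, for $s\le r$,
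$$\|DG\|_{L^2(D(a,r))}\le C\operatorname*{osc}_{D(a,2r)}G,\qquad \operatorname*{osc}_{D(a,s)}G\le C(s/r)^\alpha\operatorname*{osc}_{D(a,2r)}G.\tag{2.2}$$

By (2.1), $u$ also solves a uniformly elliptic equation $a^{jk}u_{jk}=0$ with measurable coefficients. If $u>0$ on $D(a,r)$, the Harnack inequality and the interior gradient estimate in two variables [GT, Chapters 9 and 12] give
$$\sup_{D(a,r/2)}\big(u+r|\nabla u|\big)\le Cu(a).\tag{2.3}$$

Consider a bounded sequence of such graphs with $\delta\to0$. By (2.2), a subsequence converges in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$. By (2.1), the limit is a minimal graph.

We will use the following elementary properties of $\rho$.

- A neighborhood of $p$ in $\Sigma$ is a graph, with gradient at most $1$, over the disk of radius $\rho(p)/2$ in $T_p\Sigma$.
- We have $\rho(p)\ge\min\{\operatorname{dist}(p,\partial\Sigma),\,1/(2\max|A|)\}$.
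- If $\rho(p)<\operatorname{dist}(p,\partial\Sigma)$, a path of length at most $\rho(p)$ joins $p$ to a point where $|N-N(p)|=1/2$.
- If $B(p,r)$ misses $\partial\Sigma$ and $|N\times e|\le1/10$ on $\Sigma\cap B(p,r)$ for a fixed unit vector $e$, then $\rho(p)\ge r$.

### 2.2. The maximum principle

A $\delta$-surface has nonpositive Gauss curvature, so no function $|X-X_0|^2$ has an interior maximum on it. Hence a relatively compact domain of its interior lies in the convex hull of its frontier.

Let $\gamma$ be a closed curve in the interior of a $\delta$-disk $\Sigma$, whose image is a finite graph. The *filling* of $\gamma$ is the union of $\gamma$ and the components of $\Sigma\setminus\gamma$ that do not contain $\partial\Sigma$. The curve is contractible in its filling, and the filling lies in the convex hull of $\gamma$.

**Lemma 1.** *Let $q$ be an interior point of a $\delta$-surface $\Sigma$, and let $f$ be a $C^2$ function near $q$ in $\mathbb R^3$. Let $\lambda_1\ge\lambda_2$ be the eigenvalues of $D^2f|_{T_q\Sigma}$. If $\lambda_1>0$ and $\lambda_1+2\lambda_2>0$, then $f|_\Sigma$ has no local maximum at $q$.*

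*Proof.* There is a symmetric endomorphism $a$ of $T_q\Sigma$, with eigenvalues in $[1,2]$, such that $\operatorname{tr}(aA)=0$. Therefore
$$\operatorname{tr}(a\nabla^2_\Sigma f)=\operatorname{tr}(aD^2f|_{T_q\Sigma})\ge\lambda_1+2\min\{\lambda_2,0\}>0.\qquad\square$$

### 2.3. Multivalued graphs

Consider the triangle
$$\Delta(t_0,t_1)=\{w=t+i\theta:\ |\theta|\le t-t_0,\ t\le t_1\}.$$
A function $u$ on it defines the *multivalued graph* $w\mapsto(e^w,u(w))$. The symbol $\nabla u$ always denotes the gradient with respect to $x=e^w$. The *separation* of $u$ is $u(w+2\pi i)-u(w)$, wherever this is defined.

If the graph lies in an embedded surface or in a leaf of a lamination, the zero set of the separation is open and closed in its convex domain. In that case the separation does not change sign.

**Lemma 2.** *There is $\delta_1>0$ with the following property. Suppose that $u$ defines a multivalued $\delta_1$-surface over $\Delta(t_0,t_1)$, that $|\nabla u|\le1$, and that the separation does not change sign. Then, for $T\ge4$ and real $t,t'\in[t_0+T,t_1-T]$,*
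$$|\nabla u(t)-\nabla u(t')|\le C/T.$$

*Proof.* Put $d(w)=\operatorname{dist}(w,\partial\Delta)-1$. Where $d\ge0$, let $\mu(w)$ be the oscillation of $\nabla u$ on the unit disk centered at $w$ in the $w$-plane. We will show that
$$\mu\,d^2\le C$$
if $\delta_1$ is small. This suffices: on the interval considered we have $d(t)\ge\frac13\min\{t-t_0,t_1-t\}$, and we may sum over unit steps.

Suppose the bound is false. Then there are examples $u_k$ with $\delta\to0$ for which $\max\mu d^2\to\infty$. Let $w_k$ be a maximum point, and write $\mu_k,d_k$ for the values there. Since $\mu_k\le2$, we have $d_k\to\infty$. Then (2.2) gives $\mu_k\to0$. By maximality, $\mu\le4\mu_k$ on $D(w_k,d_k/2)$.

After a rotation and a dilation of $\mathbb R^3$, we may assume $w_k=0$. Put $b_k=\nabla u_k(0)$ and
$$v_k=\frac{u_k-u_k(0)-b_k\cdot(x-1)}{\mu_k}.$$
The oscillation of $\nabla v_k$ equals $1$ on the unit disk centered at $w=0$. It is at most $4$ on the unit disks centered in $D(0,d_k/2)$.

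By (2.2), a subsequence of $v_k$ converges in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$ to a function $v$ on the universal cover of $\mathbb C\setminus\{0\}$. We may also assume that $b_k\to b$. Since $\nabla u_k\to b$ locally uniformly, (2.1) gives the constant coefficient equation
$$g^{jl}(b)v_{jl}=0.$$
Interior estimates for this equation give $|x||D^2v|\le C$. Affine functions of $x$ have zero separation, so the separation of $v$ does not change sign.

After a real linear change of variable $x\mapsto\zeta$, the function $v$ is harmonic. Then $\zeta v_{\zeta\zeta}$ is a bounded entire function of $\log\zeta$, and so it equals a constant $a$. Consequently
$$v=2\operatorname{Re}(a\zeta\log\zeta)+\text{an affine function}.$$
Its separation is $\pm2\operatorname{Re}(2\pi i\,a\zeta)$, which changes sign unless $a=0$. Thus $\nabla v$ is constant. This contradicts the normalization of its oscillation. $\square$

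**Lemma 3.** *Let $u_1>u_2$ define multivalued minimal graphs, with gradients at most $1$, over the interior of $\Delta(t_0,t_1)$, where $t_1-t_0\ge3$. Then $v=u_1-u_2$ satisfies*
$$v(t_1-1)\le C(t_1-t_0)^C\,v(t_0+1).$$

*Proof.* The function $v$ solves a uniformly elliptic equation in divergence form, and this remains true in the conformal variable $w$. The two points are joined by a chain of $O(\log(t_1-t_0))$ overlapping disks whose doubles lie in the triangle. Apply Moser's Harnack inequality on each of them. $\square$

### 2.4. Minimal laminations

A leaf of a lamination is a *limit leaf* if its plaques are limits of other plaques. The union of the limit leaves is relatively closed. We use the following published results.

**(M1)** The two-sided cover of a limit leaf of a minimal lamination is stable [MPR1]. At the center of a compact geodesic ball of radius $r$ in a two-sided stable minimal surface of $\mathbb R^3$, one has $|A|\le C/r$ [Sc]. In particular, such a surface is a plane if it is complete.

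**(M2)** A minimal lamination of a punctured ball $B(p,r)\setminus\{p\}$ with $|A|\le C/|X-p|$ near $p$ extends to a minimal lamination of $B(p,r)$ [MPR2, Theorem 1.1].

**(M3)** Let $S_0\subset\mathbb R^3$ be closed and countable, possibly empty. If a minimal lamination of $\mathbb R^3\setminus S_0$ has a leaf whose closure is a plane, then each of its non-flat leaves has infinite genus. This is part of the Structure Theorem for Singular Minimal Laminations [MPR3].

**(M4)** A non-flat, properly embedded, simply connected minimal surface of $\mathbb R^3$ is a helicoid [MR]. A helicoid meets every other properly immersed minimal surface [HM].

## 3. Structure of embedded $\delta$-disks

We first prove Theorems 3 and 4. Fix $\eta\in(0,1/100]$ and $K=10/\eta^2$.

We call a sequence of $\delta_i$-disks $\Sigma_i$ *admissible* if:

- $\delta_i\to0$ and $\operatorname{dist}(0,\partial\Sigma_i)\to\infty$;
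- for some $R_i\to\infty$, the disk $\Sigma_i$ is $\eta$-helicoidal up to scale $1/4$ at every point of $\Sigma_i\cap B(0,R_i)$.

If $\Sigma_i$ is admissible, the points $q_i$ are bounded and $0<r_i\le1$, then $(\Sigma_i-q_i)/r_i$ is also admissible. Claims 1 to 7 classify the limits of admissible sequences.

Let $\Sigma_i$ be admissible. Pass to a subsequence for which the sets
$$\{(q,T_q\Sigma_i,\tau):\ q\in\Sigma_i,\ \tau\ge\rho(q)\}$$
converge locally in the Hausdorff sense. Let $Z\subset\mathbb R^3$ be the limit of the $\Sigma_i$. Let $S\subset Z$ be the closed set of limits of points $q_i\in\Sigma_i$ with $\rho(q_i)\to0$. We call the points of $S$ *singular* and those of $\mathcal L=Z\setminus S$ *regular*.

Near a regular point, $\rho$ has a uniform positive lower bound. The $\Sigma_i$ therefore consist there of graphs of uniform size, which subconverge in $C^1$ to minimal graphs. By embeddedness, two limit graphs cannot meet transversally. So they coincide near any common point. As in [CM3, Appendix B], we obtain:

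**(L1)** $\mathcal L$ is a minimal lamination of $\mathbb R^3\setminus S$. If $q_i\in\Sigma_i$ and $q_i\to q\notin S$, then $T_{q_i}\Sigma_i\to T_q\mathcal L$.

Let $\Omega$ be a compact connected smooth domain in a two-sided leaf that is not a limit leaf. For large $i$, the part of $\Sigma_i$ in a thin normal neighborhood of $\Omega$ is a finite covering of $\Omega$. Its sheets are ordered by height, so the covering is trivial. Hence:

**(L2)** For such $\Omega$ and large $i$, the disk $\Sigma_i$ contains normal graphs over $\Omega$ that converge to $\Omega$ in $C^1$.

In what follows $t_1=\log(1/8)$.

**Claim 1.** *Suppose that $\Sigma$ is $\eta$-helicoidal at $0$ up to scale $1/4$, with axis $e_3$, and that $\partial\Sigma$ misses $B(0,1)$. Let $2K\rho(0)\le r<1/8$. Then $\Sigma$ contains a multivalued graph $u$ over $\Delta(\log r,t_1)$ such that*
$$|\nabla u|\le2\eta,\qquad|u-z_r|\le3\eta e^t,$$
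*for some $z_r\in[r/5,r/3]$.*

*Proof.* By (H1), there is a point of $\Sigma$ within $1.04\,\eta r$ of $(r,r/4)$. By (H2), the slope of $\Sigma$ is at most $2\eta$ around that point. Moving along its sheet, we find $(r,z_r)\in\Sigma$ with $z_r\in[r/5,r/3]$.

Starting at this point, lift to $\Sigma$ the curves $x=e^w$, where $w$ runs along a segment of the triangle issuing from the vertex $\log r$. Along such a curve $|dx|\le\sqrt2\,e^t\,dt$. As long as $|z|\le|x|$, condition (H2) applies and gives $|z-z_r|\le3\eta e^t$. This implies $|z|<|x|/2$, so the lifts exist on the whole triangle. They define $u$. $\square$

**Claim 2.** *Every $p\in S$ is the center of a minimal graph $D_p$, of gradient at most $2\eta$, over a planar disk of radius $1/8$. It satisfies $D_p\cap S=\{p\}$, and $D_p\setminus\{p\}$ lies in a limit leaf of $\mathcal L$.*

*Proof.* Take $q_i\to p$ with $\rho(q_i)\to0$. Along a subsequence, the axes at $q_i$ converge. Choose coordinates in which $p=0$ and the limit axis is $e_3$. By (H2), the set $S\cap B(0,1/4)$ lies in the cone $\{|x|\le\eta|X|\}$.

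Passing to the limit in Claim 1, we obtain for each $r\in(0,1/8)$ a multivalued minimal graph $u_r$ in a leaf of $\mathcal L$, satisfying the bounds stated there. Along a sequence $r\to0$, the $u_r$ converge locally on the half-plane $\{t<t_1\}$ to a multivalued minimal graph $u$. This graph lies in a leaf, and $|u|\le3\eta e^t$.

The separation of $u$ either vanishes identically or has no zeros. In the second case, apply Lemma 3 to $u$ and $u(\cdot+2\pi i)$. The absolute value of the separation at $t_1-1$ is then at most $C(t_1-t_0)^Ce^{t_0}$ for every $t_0\le t_1-3$, which is impossible.

So $u$ is single valued on the punctured disk. Isolated singularities of the minimal surface equation are removable, and we obtain the graph $D_p$. It meets the cone only at $p$.

At $w=1+\log r$ we have
$$0<r/5-6\eta e\,r\le u_r-u\le r.$$
Both graphs lie in leaves, so $u_r>u$ throughout the interior of $\Delta(\log r,t_1)$. For small $r$, Lemma 3 gives
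$$0<(u_r-u)(t_1-1)\le Cr|\log r|^C.$$
The right side tends to zero with $r$. Hence $D_p\setminus\{p\}$ lies in a limit leaf. $\square$

**Claim 3.** *Every limit leaf of $\mathcal L$ has the form $P\setminus S$, where $P$ is a plane and $P\cap S$ is discrete.*

*Proof.* Let $L$ be a limit leaf. Let $\gamma:[0,1)\to L$ be a path of finite length with no limit in $L$. It converges in $\mathbb R^3$ to a point $p$, which must be singular. We show that $\gamma$ ends in $D_p$.

We may assume that $\gamma\subset B(p,1/100)$. Suppose that $\gamma$ meets some $D_q$ with $q\in S\cap B(p,1/100)$. Then it stays in $D_q$, because it can reach neither $q$ nor $\partial D_q$. Hence $p\in D_q$ and $q=p$, as desired.

Suppose now that $\gamma$ meets none of these disks. Then it lies on one side of $D_p$, say above.

*First, singular points above $D_p$ do not accumulate at $p$.* Otherwise, take such points $q_k\to p$. A subsequence of the $D_{q_k}$ converges to a minimal disk through $p$ that is tangent to $\mathcal L$ at regular points. This disk cannot meet $D_p\setminus\{p\}$ transversally, so it agrees with $D_p$ near $p$.

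Thus, in a small cylinder around $p$, the $D_{q_k}$ are graphs converging to $D_p$. They do not meet $D_p$ there. Indeed, a common point would be regular, so the two graphs would coincide, and we would get $p\in D_{q_k}$. They therefore lie above $D_p$. For large $k$ they separate a fixed point of a tail of $\gamma$ from $p$. Then $\gamma$ meets $D_{q_k}$, contrary to our assumption.

It follows that, for a small ball $B$ centered at $p$, the parts of limit leaves lying on or above $D_p$ form a minimal lamination of $B\setminus\{p\}$. Let $X$ be a point of this lamination, strictly above $D_p$ and close to $p$. The closed geodesic ball of radius $|X-p|/2$ around $X$ in its leaf stays above $D_p$ and away from $S$. It is therefore compact.

By (M1), we get $|A|\le C/|X-p|$. By (M2), the lamination extends across $p$. Since $\gamma$ converges to $p$, it ends in the plaque through $p$, which is part of $D_p$. This is a contradiction, so $\gamma$ does end in $D_p$.

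Now add to $L$ all points $p\in S$ with $D_p\setminus\{p\}\subset L$. We obtain a complete minimal surface in which the added points form a closed discrete set. Points have zero capacity, so its two-sided cover is stable. By (M1), the surface is a plane. $\square$

We say that the limit is *planar* if the closures of the leaves of $\mathcal L$ are parallel planes.

**Claim 4.** *Either the limit is planar, or $S=\emptyset$ and $Z$ is a helicoid.*

*Proof.* Let $\Pi$ be the union of the planes in Claim 3. It contains $S$ by Claim 2, and it is closed. Its planes are parallel, because each meets $S$ in a discrete set and leaves do not cross.

Let $U$ be a component of $\mathbb R^3\setminus\Pi$. It is an open slab, an open half-space or all of $\mathbb R^3$. The set $Z\cap U$ is a properly embedded surface in $U$, hence two-sided. Its flat components cannot cross $\partial U$, so they are planes parallel to those of $\Pi$ and to each other.

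Suppose that $L$ is a non-flat component. We show that it is simply connected. Let $\gamma$ be a loop of $L$ in general position. By (L2), it lifts to closed curves $\gamma_i\subset\Sigma_i$ converging to $\gamma$. Their fillings lie in their convex hulls, and hence in a fixed compact subset of $U$. The fillings are connected, so for large $i$ they lie in a tubular neighborhood of $L$. Projecting to $L$, we see that $\gamma$ is contractible.

If $U\ne\mathbb R^3$, then $L\cup(\partial U\setminus S)$ is a minimal lamination of the complement of the closed discrete set $S\cap\partial U$. This contradicts (M3). Therefore $U=\mathbb R^3$ and $S=\emptyset$. By (M4), $Z=L$ is a helicoid. $\square$

**Claim 5.** *Suppose that the limit is planar and horizontal. Let $q_i\in\Sigma_i$ be bounded, and let $\rho(q_i)\le r_i\to0$. Then every subsequential limit $Z'$ of $(\Sigma_i-q_i)/r_i$ is either planar and horizontal, or a helicoid with vertical axis.*

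*Proof.* The rescaled sequence is admissible, so Claim 4 applies to $Z'$. It remains to identify the direction.

Apply Claim 1 at $q_i$, in coordinates adapted to its axis, with $r=2Kr_i$. Put $t_0=\log(2Kr_i)$. For real $t$, let $X_i(t)$ be the corresponding point of the multivalued graph. Condition (H2) applies throughout $B(X_i(t),e^t/10)$.

Fix $T\ge4$. Along a subsequence, $X_i(t_1-T)$ converges to a regular point of $Z$. By (L1), the tangent planes at these points converge to the horizontal plane.

Similarly, $(X_i(t_0+T)-q_i)/r_i$ subconverges to a regular point $Y_T$ of $Z'$. By Lemma 2, the tangent plane of $Z'$ at $Y_T$ is within $C/T$ of the horizontal. If $Z'$ is planar, we conclude by letting $T\to\infty$.

Suppose that $Z'$ is a helicoid. On $Z'\cap B(Y_T,Ke^T/5)$ we have $|N\times e|\le\eta$ for some unit vector $e$. The normal of a helicoid rotates at a constant rate along its axis. So the distance from $Y_T$ to the axis tends to infinity with $T$. The normal at $Y_T$ then approaches the direction of the axis, which must be vertical. $\square$

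For the next two claims, assume that $S\ne\emptyset$ and that the limit planes are horizontal. By Claims 2 and 3, $S$ meets every horizontal plane in a discrete set.

We call a point of $\Sigma_i$ *steep* if $|N\times e_3|\ge1/10$ there, and *vertical* if its tangent plane is vertical.

**Claim 6.** *The following hold.*

1. *Every singular point is a limit of vertical points.*
2. *Let $q_i$ be a bounded sequence of vertical points and let $R>\sup|z(q_i)|$. For large $i$, there is a path in $\Sigma_i$ through $q_i$ that joins the heights $-R$ and $R$ and stays within $o(1)$ of the vertical line through $q_i$.*
3. *$S$ is a union of vertical lines, and $Z=\mathbb R^3$.*

*Proof.* First, $\rho(q_i)\to0$ for every bounded sequence of steep points. Otherwise, along a subsequence, graphs of uniform size through $q_i$ converge to a minimal graph that is not horizontal at $q=\lim q_i$. This graph meets the horizontal plane through $q$ in an arc. The arc contains regular points arbitrarily close to $q$, which contradicts (L1).

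Now rescale by $\rho(q_i)$ around such steep points. By Claim 5, any limit is planar and horizontal, or a vertical helicoid. The first case is excluded by the preceding argument, since the origin is a steep point with $\rho=1$. So every such limit is a vertical helicoid.

The vertical points of this helicoid form its axis, and $N\cdot e_3$ changes sign across the axis. By (L2), every point of the axis is a limit of vertical points of the rescaled disks. These can be taken on the sheet through the origin.

To prove (1), let $q_i\to p$ with $\rho(q_i)\to0$. A path of length at most $\rho(q_i)$ joins $q_i$ to a point where $|N-N(q_i)|=1/2$. At least one of its two endpoints is steep. Rescaling at that endpoint, we find vertical points converging to $p$.

To prove (2), fix a bounded set and $\epsilon>0$. The convergence to a vertical helicoid, applied to an arbitrary sequence of vertical points, gives the following for all large $i$. Every vertical point $q$ in the bounded set has $\rho(q)<\epsilon$. Moreover, it is joined in $\Sigma_i$, by paths of length at most $2\rho(q)$, to vertical points $q^\pm$ with
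$$|q^\pm-q\mp\rho(q)e_3|\le\epsilon\rho(q).$$

Iterate this step upwards and downwards. For fixed $i$, the function $\rho$ has a positive lower bound on the bounded set. So the heights $\pm R$ are reached in finitely many steps. The horizontal displacement of the successive vertical points is at most $\epsilon/(1-\epsilon)$ times their vertical displacement. As $\epsilon$ is arbitrary, this proves (2).

The vertical points of these chains have $\rho\to0$, and their spacing tends to zero. Hence the vertical line through any singular point lies in $S$. By Claims 2 and 3, every horizontal plane is then contained in $Z$. This proves (3). $\square$

This use of helicoids to locate the singular set is due to Meeks [Me] in the minimal case. The next argument is related to the exclusion of a second singular line in [MT2]. Here the number of staircases around each line need not be bounded.

**Claim 7.** *$S$ is a single line.*

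*Proof.* The projection $S'$ of $S$ to the plane is closed and discrete. Suppose it contains two distinct points $a_1,a_2$. Choose polygonal loops $\beta_1,\beta_2$ in $\mathbb C\setminus S'$, based at a point $b$, that freely generate $\pi_1(\mathbb C\setminus\{a_1,a_2\},b)$.

For large $i$, the set $\Sigma_i\cap(\{b\}\times[-1,1])$ is finite. Number its points by increasing height. By (L1), the loops $\beta_j^{\pm1}$ can be lifted to $\Sigma_i$ from any of these points with $|z|<1/2$. The height changes by $o(1)$ along each lift.

Lifting preserves the order of the points, by embeddedness. It also takes consecutive points to consecutive points, because an intermediate point could be lifted backwards. So lifting $\beta_j$ shifts the numbering by a fixed integer.

Shifts commute. Since $Z=\mathbb R^3$, we may start at height $o(1)$. The commutator $\beta_1\beta_2\beta_1^{-1}\beta_2^{-1}$ then lifts to a closed curve $\gamma_i$ at height $o(1)$. Its filling $F_i$ is also at height $o(1)$.

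The commutator is not contractible in $\mathbb C\setminus\{a_1,a_2\}$. Hence $F_i$ contains a point $y_i$ over $a_1$ or $a_2$. After taking a subsequence and relabelling, we may assume that it lies over $a_1$.

Choose $\tau>0$ such that $\overline D(a_1,2\tau)$ misses both loops. A connected subset of $\Sigma_i$ lying over this disk and containing $y_i$ is disjoint from $\gamma_i$. It is therefore contained in $F_i$. In particular,
$$\text{no such connected set reaches height }1.\tag{3.1}$$

Let $W_i$ be the component of $\Sigma_i\cap(\overline D(a_1,\tau)\times\mathbb R)$ containing $y_i$. It is compact and lies in $F_i$. By Claim 6(2) and (3.1), it contains no vertical point when $i$ is large. Its projection is then a covering of $\overline D(a_1,\tau)$, so $W_i$ is a graph over that disk.

By Claim 6(1) and (2), some path of $\Sigma_i$ lying over $D(a_1,\tau)$ joins the heights $-1$ and $1$. This path must meet $W_i$, which contradicts (3.1). $\square$

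**Proof of Theorem 3.** Call a pair $(p,r)$ *bad* if $\Sigma$ is not $\eta$-helicoidal at $p$ up to scale $r$. A bad pair satisfies $r\ge K\rho(p)$. So, on a fixed disk, the ratio $\operatorname{dist}(p,\partial\Sigma)/r$ is bounded over the bad pairs.

Suppose that the theorem fails. Then there are $\delta_i$-disks $\Sigma_i$, with $\delta_i\to0$, for which the supremum $\Lambda_i$ of this ratio tends to infinity. Choose a bad pair with ratio greater than $\Lambda_i/2$. Translate and dilate so that this pair is $(0,1)$.

Then $d_i=\operatorname{dist}(0,\partial\Sigma_i)>\Lambda_i/2$. If $q\in\Sigma_i\cap B(0,d_i/2)$, the pair $(q,1/4)$ has ratio at least $2d_i>\Lambda_i$, so it is not bad. Thus the sequence is admissible. By Claim 4, after taking a subsequence and rotating, its limit is planar and horizontal, or a vertical helicoid.

Since $(0,1)$ is bad, there is a point $X_i$ at which (H1) or (H2) fails for the axis $e_3$, with
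$$K\rho(0)\le r_i:=|X_i|\le1.$$
Consider the admissible sequence $\Sigma_i'=\Sigma_i/r_i$. It satisfies $\rho(0)\le1/K$. Pass to a subsequence with limit $Z'$ and with $X_i/r_i\to X$, where $|X|=1$.

The limit $Z'$ is again planar and horizontal, or a vertical helicoid. This is clear if $r_i$ has a positive limit. If $r_i\to0$, then $0\in S$ and Claim 5 applies. We reach a contradiction in both cases.

*Case 1: $Z'$ is planar.* Since $\rho(0)\le1/K$, the ball $\overline B(0,1/K)$ contains a singular point. By Claims 6 and 7, $Z'=\mathbb R^3$ and the singular set is a single vertical line. Hence (H1) holds at $X_i$ for large $i$. If $|X\times e_3|\ge\eta>1/K$, then $X$ is regular and its tangent plane is horizontal. By (L1), condition (H2) also holds at $X_i$ for large $i$. This is a contradiction.

*Case 2: $Z'$ is a helicoid.* Up to a translation and a rotation about $e_3$, it is parametrized by $(se^{i\theta},a\theta)$. Its principal curvatures are $\pm a/(a^2+s^2)$.

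Since $\rho(0)\le1/K$, the normal of $Z'$ changes by $1/2$ along a path of length at most $1/K$ starting at the origin. So $|a|/(a^2+s^2)\ge K/2$ somewhere on this path. At that point $|s|\le1/K$, and also $|a|\le2/K$. Thus the axis passes within $2/K$ of the origin.

It follows that
$$\operatorname{dist}(X,Z')\le\pi|a|/2<\eta.$$
Moreover, if $X\in Z'$ and $|X\times e_3|\ge\eta$, then
$$|N(X)\times e_3|\le\frac{2/K}{\eta-2/K}<\eta.$$
Again both (H1) and (H2) hold at $X_i$ for large $i$, a contradiction. $\square$

**Proof of Theorem 4.** By Theorem 3, the sequence is admissible once finitely many terms are discarded. Apply Claims 4, 6 and 7. $\square$

From now on, $\delta_0$ and $c$ are the constants of Theorem 3 for $\eta=1/100$. The remaining theorems follow from a pointwise form of the one-sided estimate.

**Lemma 4.** *There are $\varepsilon_0,c_0>0$ with the following property. Let $\Sigma\subset\{z>0\}$ be a $\delta_0$-disk and let $p\in\Sigma$. Suppose that $0<d\le\operatorname{dist}(p,\partial\Sigma)$ and $z(p)\le\varepsilon_0d$. Then $\Sigma$ contains a graph $u$ over $D(x(p),c_0d)$ passing through $p$, with*
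$$u+d|\nabla u|\le Cz(p).$$

*Proof.* We may assume that $d=1$ and $\varepsilon_0<c/2$. If $K\rho(p)\le c$, then (H1) at $p-ce_3$ produces a point of $\Sigma$ of negative height. Hence $\rho(p)>c/K$.

Near $p$, the disk is therefore a graph of definite size over $T_p\Sigma$. By (2.2), this graph has a uniform $C^{1,\alpha}$ bound. Since it lies in $\{z>0\}$, the plane $T_p\Sigma$ is as close to horizontal as we wish when $\varepsilon_0$ is small.

By the definition of $\rho$, the disk then contains a graph of gradient at most $1$ over $D(x(p),c/(2K))$. Apply (2.3). $\square$

**Proof of Theorem 2.** Lemma 4 applies, with $d=1/2$, at every point of $\Sigma\cap B(0,3/2)$ of height at most $\varepsilon_0/2$.

Starting at $p$, lift to $\Sigma$ the unit speed segments joining $x(p)$ to the points of $D(0,5/4)$. As long as Lemma 4 applies, we have $|(\log z)'|\le C$ along these lifts. Their heights are therefore at most $Cz(p)$. If $\varepsilon$ is small, they never leave the region where the lemma applies.

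The lifts define a graph $u$ over $D(0,5/4)$ with $u+|\nabla u|\le Cz(p)$. The remaining bounds follow from (2.2). The part of this graph in $B(0,1)$ is open and closed in $\Sigma\cap B(0,1)$, which gives the last assertion. $\square$

The passage from a one-sided estimate to Collin's theorem is due to Colding and Minicozzi [CM1]. We replace the catenoid barriers of the minimal case by explicit strict barriers.

**Proof of Theorem 5.** We may assume that $E\subset\{z>0\}$ and $\partial E\subset B(0,1)$.

*Step 1. Every $q\in E$ with $|q|\ge20$ lies in a $\delta_0$-disk $\Sigma\subset E$ with $\operatorname{dist}(q,\partial\Sigma)\ge|q|/20$.*

Choose $s\in[|q|/20,|q|/10]$ such that $\partial B(q,s)$ is transverse to $E$. Let $\Sigma$ be the component of $E\cap\overline B(q,s)$ containing $q$.

Suppose that a component of $\partial\Sigma$ is essential in $E$. Together with $\partial E$, it bounds a compact annulus. Let $r$ be the distance to the line through $0$ and $q$. Let $h$ be the coordinate along that line, vanishing at $q/2$.

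The function $f=r^2-h^2/4$ is negative on the boundary of the annulus and nonnegative where $h=0$. So it has an interior maximum. But on any plane the eigenvalues of $D^2f$ satisfy $\lambda_1=2$ and $\lambda_2\ge-1/2$. This contradicts Lemma 1.

Each component of $\partial\Sigma$ therefore bounds a disk in $E$. By the convex hull property, that disk lies in $\overline B(q,s)$. Hence $\Sigma$ is a disk.

*Step 2. For large $R$, the set $E\cap\partial B(0,R)$ contains a point with $z\le10+\sqrt{80R}$.*

Suppose not. Let $E'$ be the component of $E\cap\overline B(0,R)$ containing $\partial E$. It is compact and reaches the sphere. For $h\le10$, put
$$f_h=|x|-\frac{(z-h)^2}{80}.$$
On $E'\cap\partial B(0,R)$ we have $f_h<0$. On $\partial E$ we have $f_h<1$ and $f_{10}<0$.

At an interior maximum of $f_h$ with value $a\in(0,20)$, the tangent plane of $E$ is that of the level set of $f_h$. On this plane, the eigenvalues of $D^2f_h$ are
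$$\lambda_1=\frac1{a+(z-h)^2/80},\qquad\lambda_2=-\frac1{2\,\big(20+(z-h)^2/80\big)}.$$
Lemma 1 excludes such a maximum.

The function $h\mapsto\max_{E'}f_h$ is continuous and is negative for $h\ll0$. It never takes a value in $(1,20)$. Hence $\max f_{10}\le1$. Since $f_{10}$ is negative on the boundary of $E'$, it follows that $\max f_{10}\le0$.

Thus $E'$ meets the plane $\{z=10\}$ in at most one point, and that point is interior. But $E'$ has points on both sides of this plane, and removing an interior point cannot disconnect it. This is a contradiction.

*Step 3. Conclusion.*

By Step 1 and Lemma 4, the slope of $E$ is at most $Cz/|x|$ at all distant points where $z/|x|$ is sufficiently small. Start from the point given by Step 2, and lift paths of length at most $10R$ in the annulus $\{R/2\le|x|\le2R\}$. As in the proof of Theorem 2, we find that $E$ has a point of height at most $C\sqrt{|x|}$ over every $x$ with $|x|$ large.

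Let $u(x)$ be the least height of a point of $E$ over $x$. Near $(x,u(x))$, the surface $E$ is a graph. By properness and embeddedness, this graph is also the lowest one over all nearby points. So $u$ is smooth on an exterior domain, and
$$|\nabla u|\le C|x|^{-1/2}.$$
Its graph is a closed noncompact subsurface of $E$ with compact frontier. It therefore contains the end of $E$.

By (2.2),
$$\int_{R\le|x|\le2R}|D^2u|^2\le C/R.$$
Summing over dyadic annuli gives $\int_E|A|^2<\infty$.

Finally, suppose that $E$ is the end of a properly embedded simply connected $\delta_0$-surface. By the last estimate, $\int_{|x|=R}|D^2u|\to0$ along a sequence $R\to\infty$. The total geodesic curvature of the corresponding curves in the graph tends to $2\pi$. By the Gauss–Bonnet formula, the total Gauss curvature of the surface is zero. Hence $A\equiv0$, and the surface is a plane. $\square$

**Proof of Proposition 6.** Choose $\lambda>1$ with $\lambda-1<\delta\sqrt{1+\lambda^2}$. Let $M$ be the rotational annulus $|x|=r(z)$, where
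$$r''=\lambda r^{2\lambda-1},\qquad r(0)=1,\qquad r'(0)=0.$$
Then $1+r'^2=r^{2\lambda}$. Up to orientation, the principal curvatures of $M$ are $r^{-\lambda-1}$ and $-\lambda r^{-\lambda-1}$.

The integral $\int_1^\infty(r^{2\lambda}-1)^{-1/2}dr$ converges. So $M$ lies in a slab, and its ends are asymptotic to two distinct parallel planes. It is complete and has an embedded tubular neighborhood of uniform width.

On the universal cover of $M$, with angular coordinate $\theta\in\mathbb R$, consider the normal graph of
$$f=\epsilon\,r^{1-\lambda}\arctan\theta.$$
We have
$$|f|+r|\nabla f|+r^2|\nabla^2f|\le C\epsilon\,r^{1-\lambda}.$$
The principal curvatures therefore change by $O(\epsilon r^{-\lambda-1})$. For small $\epsilon$, the normal graph is a complete, simply connected $\delta$-surface contained in a slab.

It is embedded, because $\theta$ is determined continuously by $r$ and the normal displacement $f$. It is not proper, because the divergent curve $\{r=1\}$ has bounded image. $\square$

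## References

[BGLZ] A. E. M. Barbieri, J. A. Gálvez, Y. Lian and K. Zhang, *Asymptotic behavior at infinity of Weingarten surfaces*, arXiv:2602.14651.

[BT] T. Bourni and G. Tinaglia, *Curvature estimates for surfaces with bounded mean curvature*, Trans. Amer. Math. Soc. 364 (2012).

[CM1] T. H. Colding and W. P. Minicozzi II, *Complete properly embedded minimal surfaces in $\mathbb R^3$*, Duke Math. J. 107 (2001).

[CM2] T. H. Colding and W. P. Minicozzi II, *Multivalued minimal graphs and properness of disks*, Int. Math. Res. Not. (2002).

[CM3] T. H. Colding and W. P. Minicozzi II, *The space of embedded minimal surfaces of fixed genus in a 3-manifold IV; Locally simply connected*, Ann. of Math. 160 (2004).

[CM4] T. H. Colding and W. P. Minicozzi II, *The Calabi–Yau conjectures for embedded surfaces*, Ann. of Math. 167 (2008).

[Co] P. Collin, *Topologie et courbure des surfaces minimales proprement plongées de $\mathbb R^3$*, Ann. of Math. 145 (1997).

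[FM] I. Fernández and P. Mira, *Elliptic Weingarten surfaces: singularities, rotational examples and the halfspace theorem*, arXiv:2203.04043.

[GT] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[HM] D. Hoffman and W. H. Meeks III, *The strong halfspace theorem for minimal surfaces*, Invent. Math. 101 (1990).

[Me] W. H. Meeks III, *Regularity of the singular set in the Colding–Minicozzi lamination theorem*, Duke Math. J. 123 (2004).

[MPR1] W. H. Meeks III, J. Pérez and A. Ros, *Limit leaves of an H lamination are stable*, J. Differential Geom. 84 (2010).

[MPR2] W. H. Meeks III, J. Pérez and A. Ros, *Local removable singularity theorems for minimal laminations*, J. Differential Geom. 103 (2016).

[MPR3] W. H. Meeks III, J. Pérez and A. Ros, *Structure theorems for singular minimal laminations*, J. Reine Angew. Math. 763 (2020).

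[MR] W. H. Meeks III and H. Rosenberg, *The uniqueness of the helicoid*, Ann. of Math. 161 (2005).

[MT1] W. H. Meeks III and G. Tinaglia, *One-sided curvature estimates for H-disks*, arXiv:1408.5233.

[MT2] W. H. Meeks III and G. Tinaglia, *Limit lamination theorem for H-disks*, arXiv:1510.05155.

[Sc] R. Schoen, *Estimates for stable minimal surfaces in three dimensional manifolds*, in Seminar on Minimal Submanifolds, Ann. of Math. Stud. 103, 1983.

[SS] R. Schoen and L. Simon, *Regularity of simply connected surfaces with quasiconformal Gauss map*, in Seminar on Minimal Submanifolds, Ann. of Math. Stud. 103, 1983.

[Si] L. Simon, *A Hölder estimate for quasiconformal maps between surfaces in Euclidean space*, Acta Math. 139 (1977).

[Ti] G. Tinaglia, *Structure theorems for embedded disks with mean curvature bounded in $L^p$*, arXiv:0712.0409.
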